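\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\SOP}{\mathrm{SOP}}
\newcommand{\NSOP}{\mathrm{NSOP}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\length}{length}

\begin{document}

\pagestyle{plain}

\title{$\mathrm{NSOP}_\infty$ fields of positive characteristic have separably closed henselizations}
\author{Claude}
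\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field of characteristic $p>0$ which admits a nontrivial valuation whose henselization is not separably closed. We show that $K$, as a pure field, has the fully finite strong order property $\SOP_\infty$. Dittmann proved this for large fields, and Pillay and Walsberg asked whether largeness can be dropped; our theorem answers their question in positive characteristic. The main step uses descent on generalized Legendre curves to define a set which is bounded away from zero and contains a geometric progression.
\end{abstract}

\maketitle

\section{The main theorem}

A valuation on a field need not be definable, but it can still leave traces in the theory of the field. The classical examples of fields with simple or $\NSOP_1$ theory are pseudo algebraically closed, and by a theorem of Frey and Prestel~\cite[Section 11.5]{FJ}, every nontrivial valuation on such a field has separably closed henselization. One would like to know whether model-theoretic tameness is already enough to force this conclusion.

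The relevant dividing line belongs to the hierarchy of Shelah~\cite{Shelah}. A structure has $\SOP_\infty$ if, in some elementary extension, there is a binary relation $R$ on tuples, definable with parameters, which has no directed cycles but admits an \emph{infinite chain}: a sequence $(x_i)_{i<\omega}$ with $R(x_i,x_j)$ whenever $i<j$. Otherwise it is $\NSOP_\infty$. This is a weak form of tameness, which holds in every stable, simple, or $\NSOP_n$ theory.

In an appendix to a paper of Pillay and Walsberg, Dittmann proved that the Frey--Prestel conclusion holds for every \emph{large} $\NSOP_\infty$ field~\cite[Theorem 1.7]{PW}. Directly after stating this result, Pillay and Walsberg ask whether it holds without largeness. The same paper gives some evidence: fields admitting an ordering or a $p$-valuation have $\SOP_\infty$. In positive characteristic there are also results under much stronger tameness hypotheses. Krupi\'nski~\cite{Krupinski} showed that nontrivial valuations on superrosy fields have divisible value group and algebraically closed residue field, and Conant, Freitag, Terry, and Ye~\cite{CFTY} recently showed that infinite stable fields are separably closed. Largeness cannot be taken for granted, however. In characteristic zero there are non-large $\NSOP_4$ fields~\cite{JY} and, assuming the geometric Lang conjecture, even non-large stable ones~\cite{CFTTWY}.

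We answer the question for all fields of positive characteristic. Write $K^h$ for the henselization of a valued field $(K,v)$.

\begin{theorem}\label{thm}
Let $K$ be a field of characteristic $p>0$, and let $v$ be a nontrivial valuation on $K$. If $K^h$ is not separably closed, then $(K,+,\cdot)$ has $\SOP_\infty$.
\end{theorem}

Throughout, ``definable'' means definable with parameters in the language of rings, and $\wp(w)=w^p-w$. The proof rests on two propositions, one for each type of cyclic extension.

\begin{proposition}\label{prop:kummer}
Let $(K,v)$ be a valued field of characteristic $p>0$, and let $\ell\neq p$ be prime. Suppose that $t\in K$, that $v(t)<0$, and that $1-t$ is not an $\ell$-th power in $K^h$. Then there is an existentially definable set $\Lambda\subseteq K^\times$ such that:
\begin{enumerate}
\item $v(\lambda)\leq 0$ for every $\lambda\in\Lambda$;
\item $t^N\in\Lambda$ whenever $N\geq 1$ divides $p^n+1$ for some $n\geq 1$.
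\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:AS}
Let $(K,v)$ be a nontrivially valued field of characteristic $p>0$, and let $a\in K$. For every $n\geq1$ there are $s,x_1,\dots,x_n\in K^\times$ with $v(s)<0$ and
\[ x_j/x_i\in s\cdot\bigl(a+\wp(K)\bigr)\qquad (1\leq i<j\leq n). \]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm}]
We assume the two propositions, which are proved in Sections~\ref{sec:kummer} and~\ref{sec:AS}. It is enough to find, in some elementary extension of $(K,v)$, a definable set $S$ and nonzero elements $x_0,x_1,\dots$ such that
\begin{equation}\label{eq:goal}
v(z)<0 \text{ for all } z\in S, \qquad x_j/x_i\in S \text{ for all } i<j.
\end{equation}
Indeed, let $R(x,y)$ say that $x\neq0$ and $y/x\in S$. The $x_i$ form an infinite chain, and there are no cycles because $R(x,y)$ implies $v(y)<v(x)$.

We first pass to a finite extension. Choose a nontrivial finite Galois extension $E/K^h$, a prime $\ell$ dividing its degree, and an intermediate field $F_0$ with $[E:F_0]=\ell$. If $\ell=p$, put $F=F_0$; by Artin--Schreier theory there is some $a\in F\setminus\wp(F)$. If $\ell\neq p$, put $F=F_0(\mu_\ell)$. Then $EF/F$ is still cyclic of degree $\ell$, so by Kummer theory some $a\in F^\times$ is not an $\ell$-th power. In either case write $F=K^h(\theta)$, and let $L=K(\theta,a)$, with the valuation induced from $F$. This is a finite separable extension of $K$ with $L^h=LK^h=F$. Since $L$ is interpretable in $K$, we may replace $K$ by $L$. Thus $a\in K$ and $F=K^h$.

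Suppose that $\ell=p$. By Hensel's lemma every element of positive valuation lies in $\wp(K^h)$, so
\[ (K,v)\models \forall w\ \ v\bigl(a+\wp(w)\bigr)\leq 0. \]
By Proposition~\ref{prop:AS} and compactness, some elementary extension $(K^*,v)$ contains nonzero elements $s,x_0,x_1,\dots$ such that $v(s)<0$ and the ratios $x_j/x_i$ with $i<j$ all lie in $S=s\cdot(a+\wp(K^*))$. This gives \eqref{eq:goal}.

Now suppose that $\ell\neq p$. After multiplying $a$ by an $\ell$-th power we may assume $v(a)<0$. Put $t=1-a$, so that $v(t)<0$, and let $\Lambda$ be given by Proposition~\ref{prop:kummer}. Put $M=8p$. By quadratic reciprocity there is an integer $b$, prime to $M$, such that $p$ is a quadratic nonresidue modulo every prime $r\equiv b \pmod M$. Such a prime divides $p^{(r-1)/2}+1$, and therefore $t^r\in\Lambda$.

We use Vinogradov's three primes theorem for arithmetic progressions~\cite{Ayoub,Zulauf}: if $M$ is even and $\gcd(b,M)=1$, then every sufficiently large integer congruent to $3b$ modulo $M$ is a sum of three primes, each congruent to $b$ modulo $M$. Fix an integer $c>0$ with $c\equiv-3b \pmod M$. If $B$ is a large enough multiple of $M$, then for every $k\geq1$ we can write
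\[ kB=c+r_1+r_2+r_3 \]
with $r_1,r_2,r_3$ primes congruent to $b$ modulo $M$. It follows that the definable set
\[ S=\{t^c\lambda_1\lambda_2\lambda_3 : \lambda_1,\lambda_2,\lambda_3\in\Lambda\} \]
contains $t^{kB}$ for all $k\geq 1$. Its elements have valuation at most $c\,v(t)<0$, so \eqref{eq:goal} holds with $x_i=t^{iB}$.
\end{proof}

The theorem applies, for instance, to every field of positive characteristic with a discrete valuation. It also applies to every field between $k(t)$ and the Hahn series field $k((t^{\bbQ}))$, if $k$ has positive characteristic and is not algebraically closed. Read in the other direction, it has the following consequences.

\begin{corollary}
Let $K$ be an $\NSOP_\infty$ field of positive characteristic.
\begin{enumerate}
\item Every nontrivial valuation on $K$ has divisible value group and algebraically closed residue field.
\item $K$ is dense in $K^{\alg}$ with respect to every nontrivial valuation on $K^{\alg}$.
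\item Every closed abelian subgroup of the absolute Galois group of $K$ is procyclic.
\end{enumerate}
\end{corollary}

\begin{proof}
The assertion in (1) holds for separably closed fields, and henselization changes neither the value group nor the residue field.

For (2), let $\Gamma$ be the value group of $(K^{\alg},v)$. Given a nonzero $\alpha\in K^{\alg}$ and $\gamma\in\Gamma$, we want $b\in K$ with $v(\alpha-b)>\gamma$. Let $H$ be the convex subgroup generated by $\gamma$ and $v(\alpha)$. If $H\neq\Gamma$, apply (1) to the coarsening $w$ with value group $\Gamma/H$. We obtain $b\in K$ with the same $w$-residue as $\alpha$, and this $b$ works. If $H=\Gamma$, then $v$ has a coarsening of rank one, which defines the same topology. A rank one valued field is dense in its henselization, which here is $K^{\sep}$, and $K^{\sep}$ is dense in $K^{\alg}$.

For (3), absolute Galois groups in positive characteristic are torsion-free, so a closed abelian subgroup which is not procyclic contains $\bbZ_\ell\times\bbZ_\ell$ for some prime $\ell$. Every field with absolute Galois group $\bbZ_\ell\times\bbZ_\ell$ carries a nontrivial henselian valuation~\cite[Section 5.4]{EP}. The fixed field of this subgroup would therefore contain the henselization of $K$ at a nontrivial valuation, contradicting Theorem~\ref{thm}.
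\end{proof}

It is easy to define infinite sets on which $v$ is negative. The difficulty in \eqref{eq:goal} is the chain, since each new term has to satisfy a condition relative to all the earlier ones. Largeness is well suited to solving such systems of equations, but without it we have no general source of rational points. In Proposition~\ref{prop:kummer} we get around this by asking only for divisors. Frobenius provides explicit points over extensions of unbounded degree, and Riemann--Roch converts them into witnesses of bounded degree.

\subsection*{Future directions}

We do not settle the question of Pillay and Walsberg in characteristic zero, since our construction depends on Frobenius in an essential way. We also do not know whether $\SOP_\infty$ can be replaced by the strict order property in Theorem~\ref{thm}. This would follow if the set $S$ in \eqref{eq:goal} could be chosen closed under multiplication.

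\section{Descent on Legendre curves}\label{sec:kummer}

Let $(K,v)$ be a nontrivially valued field of characteristic $p>0$; in particular, $K$ is infinite. Fix a prime $\ell\neq p$. For $\lambda\in K\setminus\{0,1\}$ and $1\leq e\leq \ell-1$, let $U=U_{\lambda,e}$ be the affine curve
\begin{equation}\label{eq:curve}
y^\ell\,(1-\lambda/x)=(1-x)^e, \qquad x\neq 0,1,\lambda.
\end{equation}
Thus $y^\ell=x(1-x)^e/(x-\lambda)$. The right side has orders $1,e,-1,-e$ at the points $0,1,\lambda,\infty$, and these orders are all prime to $\ell$. So $U$ extends to a smooth, projective, geometrically integral curve $C$, and $x\colon C\to\bbP^1$ is a tame cover of degree $\ell$, totally ramified over exactly these four points. The complement of $U$ consists of four $K$-points $P_0,P_1,P_\lambda,P_\infty$. By Riemann--Hurwitz, $C$ has genus $g=\ell-1$. For $\ell=2$ it is a form of the Legendre elliptic curve.

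By a \emph{finite $K$-algebra} we mean a nonzero commutative $K$-algebra of finite dimension. Let $\Delta_{\lambda,e}\subseteq K^\times$ be the set of all elements
\begin{equation}\label{eq:norm}
c^\ell\,\Nm_{A/K}(1-x),
\end{equation}
where $c\in K^\times$, $A$ is a finite $K$-algebra, and $(x,y)\in U_{\lambda,e}(A)$. Modulo $\ell$-th powers, these are the values of a standard descent map on divisor classes, as in Poonen and Schaefer~\cite{PS}. We will use the formula
\begin{equation}\label{eq:length}
\Nm_{A/K}(z)=\prod_{\mathfrak m}\Nm_{(A/\mathfrak m)/K}(z \bmod \mathfrak m)^{\length(A_{\mathfrak m})},
\end{equation}
where $\mathfrak m$ runs over the maximal ideals of $A$. It follows by taking a composition series of $A$ as a module over itself.

We will prove Proposition~\ref{prop:kummer} after three lemmas. The first shows that the quantifier over $A$ can be made first-order.

\begin{lemma}\label{lem:definable}
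Every element of $\Delta_{\lambda,e}$ can be written in the form \eqref{eq:norm} with $\dim_KA=2\ell-2$. Consequently the sets $\Delta_{\lambda,e}$ are existentially definable, uniformly in $\lambda$.
\end{lemma}

\begin{proof}
Consider the function $f=1-x$ on $C$. It satisfies
\[ \dv(f)=\ell P_1-\ell P_\infty, \qquad f(P_0)=1. \]
For a divisor $Z=\sum n_PP$ whose support avoids $P_1$ and $P_\infty$, write
\[ f(Z)=\prod_P \Nm_{K(P)/K}\bigl(f(P)\bigr)^{n_P}. \]
If $A$ is a finite $K$-algebra and $(x,y)\in U(A)$, then \eqref{eq:length} and transitivity of norms give $\Nm_{A/K}(1-x)=f(Z)$ for a divisor $Z$ supported on $U$.

Put $n=2g-\deg Z$, which may be negative. The divisor $Z+nP_0$ has degree $2g$, so its complete linear system is base point free. Since $K$ is infinite, this system has a member $Z'$, defined over $K$, which avoids the four points of $C\setminus U$. Write $Z'-Z-nP_0=\dv(h)$ with $h\in K(C)^\times$. This divisor avoids $P_1$ and $P_\infty$, so Weil reciprocity gives
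\[ \frac{f(Z')}{f(Z)}=f(\dv h)=h(\dv f)=\left(\frac{h(P_1)}{h(P_\infty)}\right)^{\ell}\in (K^\times)^\ell. \]
Let $A'$ be the coordinate ring of the finite subscheme $Z'\subseteq U$. It has dimension $2g=2\ell-2$, and the inclusion of $Z'$ is a point $(x',y')\in U(A')$ with $\Nm_{A'/K}(1-x')=f(Z')$. This proves the first assertion.

For the second, describe an algebra of dimension $2\ell-2$ by its structure constants. The algebra axioms, the equation \eqref{eq:curve}, the invertibility of $x$, $1-x$ and $x-\lambda$, and the value of the norm can all be expressed by existential formulas in $\lambda$, these constants, and the coordinates of $x$ and $y$.
\end{proof}

The second lemma gives a local obstruction when $\lambda$ is close to zero.

\begin{lemma}\label{lem:local}
If $v(\lambda)>0$, then every element of $\Delta_{\lambda,e}$ is an $\ell$-th power in $K^h$.
\end{lemma}

\begin{proof}
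Norms commute with extension of scalars. By \eqref{eq:length}, applied to $A\otimes_KK^h$ over $K^h$, it is enough to show that $1-x$ is an $\ell$-th power in $F$ whenever $F/K^h$ is a finite field extension and $(x,y)\in U(F)$.

The field $F$ is henselian of residue characteristic $p\neq\ell$. Since
\[ v(x)+v(\lambda/x)=v(\lambda)>0, \]
at least one of $1-x$ and $1-\lambda/x$ has residue $1$, and is therefore an $\ell$-th power. In the first case we are done. In the second, \eqref{eq:curve} shows that $(1-x)^e$ is an $\ell$-th power, and $e$ is prime to $\ell$.
\end{proof}

The third lemma produces elements of $\Delta_{\lambda,e}$. The point we use is a variant of Ulmer's explicit point on the Legendre curve~\cite{Ulmer}, which was extended to higher genus in~\cite{BHPPPSSU}.

\begin{lemma}\label{lem:points}
Let $t\in K$ be transcendental over $\bbF_p$, let $Q=p^n$ with $n\geq1$, and let $N\geq1$ divide $Q+1$. If $e\in\{1,\dots,\ell-1\}$ is congruent to $Q$ modulo $\ell$, then
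\[ 1-t\in\Delta_{t^N,\,e}. \]
\end{lemma}

\begin{proof}
Put $\lambda=t^N$, which is neither $0$ nor $1$. Let $m=(Q+1)/N$ and
\[ A=K[u]/(u^m-t). \]
Then $u$ is a unit and $u^{Q+1}=\lambda$. Multiplication by $u$ has characteristic polynomial $X^m-t$, so
\[ \Nm_{A/K}(1-u)=1-t. \]
In particular $1-u$ is a unit. Since $Q$ is a power of the characteristic,
\[ 1-\lambda/u=1-u^Q=(1-u)^Q, \]
and so $u-\lambda$ is a unit as well. The same identity shows that
\[ (x,y)=\bigl(u,\ (1-u)^{(e-Q)/\ell}\bigr) \]
satisfies \eqref{eq:curve}. It is therefore a point of $U_{\lambda,e}(A)$ with the required norm.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kummer}]
Since $v(t)\neq0$, the valuation is nontrivial and $t$ is transcendental over $\bbF_p$. Define
\[ \Lambda=\{\lambda\in K\setminus\{0,1\} : 1-t\in\Delta_{\lambda,e}\text{ for some }1\leq e\leq\ell-1\}. \]
This set is existentially definable by Lemma~\ref{lem:definable}. As $1-t$ is not an $\ell$-th power in $K^h$, Lemma~\ref{lem:local} gives (1). Finally, Lemma~\ref{lem:points} gives (2).
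\end{proof}

\section{Simultaneous Artin--Schreier equations}\label{sec:AS}

For $\ell=p$ the chain can be built one term at a time, because the relevant curves are rational over a perfect field. The algebraic group in the next proof is the one Kaplan, Scanlon, and Wagner~\cite{KSW} used to study NIP and simple fields. We include the argument in the form we need.

\begin{lemma}\label{lem:KSW}
Let $F$ be an infinite perfect field of characteristic $p>0$, let $a\in F$, and let $z_1,\dots,z_k\in F$ be linearly independent over $\bbF_p$. Then there are infinitely many $y\in F$ such that $z_iy\in a+\wp(F)$ for every $i$.
\end{lemma}

\begin{proof}
In the affine space with coordinates $(y,w_1,\dots,w_k)$, consider
\[ X\colon\ z_iy=a+\wp(w_i)\quad(1\leq i\leq k), \qquad G\colon\ z_iy=\wp(w_i)\quad(1\leq i\leq k). \]
Then $G$ is a closed subgroup of $\bbG_a^{k+1}$ and $X$ is a $G$-torsor. Both are finite \'etale over the $y$-line, so $G$ is smooth of dimension one.

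A nontrivial $\bbF_p$-linear combination of the functions $z_iy$ has a simple pole at infinity. It cannot lie in $\wp(F^{\alg}(y))$, because every pole of a function $\wp(h)$ has order divisible by $p$. By Artin--Schreier theory, $G$ is geometrically connected. A smooth connected unipotent group of dimension one over a perfect field is isomorphic to $\bbG_a$, and $H^1(F,\bbG_a)=0$. Hence $X\cong\bbA^1_F$. Thus $X(F)$ is infinite, and so is its image in the $y$-line.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:AS}]
Let $F$ be the perfect closure of $K$, and fix $s_0\in K$ with $v(s_0)<0$. We construct $y_1,\dots,y_n\in F^\times$, with inverses linearly independent over $\bbF_p$, such that
\begin{equation}\label{eq:perfect}
y_j/y_i=s_0\bigl(a+\wp(w_{ij})\bigr)\qquad(i<j)
\end{equation}
for some $w_{ij}\in F$. Take $y_1=1$. Given $y_1,\dots,y_k$, apply Lemma~\ref{lem:KSW} with $z_i=1/(s_0y_i)$. The $\bbF_p$-span of $1/y_1,\dots,1/y_k$ is finite, so among the infinitely many solutions there is a nonzero $y_{k+1}$ whose inverse lies outside it.

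Choose a power $q$ of $p$ such that all the $y_i^q$ and $w_{ij}^q$ belong to $K$, and put $x_i=y_i^q$ and $s=s_0^q$. Then $v(s)<0$, and raising \eqref{eq:perfect} to the $q$-th power gives
\[ x_j/x_i=s\bigl(a^q+\wp(w_{ij}^q)\bigr). \]
Since $a^q-a\in\wp(K)$, the right side lies in $s\cdot(a+\wp(K))$.
\end{proof}

\end{document}
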